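# Breathers and Failure of Geostrophic Adjustment for One Dimensional Rotating Shallow Water System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that geostrophic adjustment fails for smooth finite energy solutions of the one dimensional rotating shallow water system. Arbitrarily close to the state of rest, in any Sobolev norm, there are solutions which oscillate forever without forming shocks or radiating. More precisely, for a dense set of geostrophic equilibria, each equilibrium is a limit of invariant tori of every finite dimension and of infinite dimension. The solutions on these tori have the potential vorticity of the equilibrium and differ from it by Schwartz functions. We also construct finite energy periodic solutions of arbitrary amplitude. The equilibrium currents decay like $|x|^{-1+o(1)}$, and the exponent is sharp: an integrable current, or one of size $o(1/|x|)$, carries no small breathers.

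## 1. Introduction and Main Results

A rotating layer of fluid released out of balance is expected to radiate inertia-gravity waves and settle into a steady current. This process, called geostrophic adjustment, goes back to Rossby [17]. Its standard nonlinear model is

$$
\begin{cases}
\partial_th+\partial_x(hu)=0,\\
\partial_t(hu)+\partial_x(hu^2+h^\gamma/\gamma)=hv,\\
\partial_t(hv)+\partial_x(huv)=-hu.
\end{cases}\tag{1.1}
$$

Here $h$ is the depth, $(u,v)$ is the velocity, and $\gamma\ge1$. Shallow water corresponds to $\gamma=2$.

Zeitlin, Medvedev and Plougonven [22] established existence and uniqueness of the adjusted state for nonnegative potential vorticity. They showed that a localized front traps no linear waves, and concluded that small imbalances adjust completely. See [2] for computations at large amplitude. Cheng, Qu and Xie [3] proved that $C^1$ small data can form singularities, whereas small smooth compactly supported data with constant potential vorticity give global solutions. The latter result uses Delort's theory [4] of dispersing Klein–Gordon waves; compare [5]. A basic question is whether a finite energy solution which remains smooth must adjust when its potential vorticity is not constant.

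The natural obstruction is a breather, that is, a spatially localized solution which is periodic or almost periodic in time. Breathers of wave equations are exceptional. Even when a linear bound state exists, its harmonics normally carry its energy to infinity [18, 20]; see also [11]. Examples are known for the sine-Gordon equation and for equations with specially chosen variable coefficients, both semilinear [1, 6] and quasilinear [10]. System (1.1) is quasilinear, has two genuinely nonlinear fields, and contains no coefficient to choose. We prove that it nevertheless has many breathers.

In the mass coordinate $d\xi=h\,dx-hu\,dt$, put $P=h^\gamma/\gamma$ and $V(P)=(\gamma P)^{-1/\gamma}=1/h$. For classical solutions away from vacuum, (1.1) is equivalent to

$$
\partial_tV(P)=\partial_\xi u,\qquad \partial_tu+\partial_\xi P=v,\qquad \partial_tv=-u;\tag{1.2}
$$

see [3, Appendix A]. The potential vorticity $\omega_0=1/h+\partial_\xi v$ is independent of $t$.

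An *equilibrium* is a smooth function $p(\xi)>0$ such that $p$, $1/p$ and all derivatives of $p$ are bounded. It represents the steady solution

$$
(h,u,v)=U_p:=(1/V(p),\,0,\,p'),\qquad \omega_0=V(p)+p''.
$$

Since $V'<0$, the maximum principle shows that $\omega_0$ determines $p$. Adjustment means that a solution with this potential vorticity converges locally to $U_p$ as $t\to\infty$.

A *breather over $p$* is a smooth nonstationary solution $U=(h,u,v)$ such that $h$ and $1/h$ are bounded, $\omega_0=V(p)+p''$, and $U-U_p$ is almost periodic in $t$ with values in $H^2(\mathbb R)$. A breather has no limit as $t\to\infty$, even in distributions.

Let $J\subset\mathbb N=\{1,2,\dots\}$ be nonempty. For a finitely supported integer vector $n=(n_i)_{i\in J}$, set $|n|=\sum2^i|n_i|$. A bounded family $\Omega=(\Omega_i)_{i\in J}$ of positive numbers is *nonresonant* if, for some $c>0$,

$$
\operatorname{dist}\big(n\cdot\Omega,\{-1,0,1\}\big)\ge c\,e^{-|n|^{1/4}}\qquad\text{for all }n\ne0.\tag{1.3}
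$$

At most $(2M+1)^{\log_2M}$ vectors have $|n|\le M$, for $M\ge1$. Thus $\sum_n e^{-|n|^{1/4}}<\infty$, and almost every $\Omega\in(0,A)^J$ is nonresonant, for any $A>0$. A single frequency $2\pi/T$ is nonresonant exactly when $T\notin2\pi\mathbb N$. We write $\langle\xi\rangle=2+|\xi|$.

**Theorem 1.** *Let $p^0$ be an equilibrium which is constant near $+\infty$ and near $-\infty$. Let $\Omega$ be nonresonant, and partition $J$ into finitely or infinitely many nonempty sets $J_1,J_2,\dots$. For every $L\ge1$ there are an equilibrium $p$ and continuous injective maps $\mathcal U_m:\mathbb T^{J_m}\to\mathcal S(\mathbb R)^3$ with the following properties.*

*(i) $p=p^0$ on $[-L,L]$, and for all $j\ge0$,*

$$
|\partial_\xi^j(p-p^0)|\le C_j\langle\xi\rangle^{-1}\exp\big(C_j\log^{3/4}\langle\xi\rangle\big).\tag{1.4}
$$

*(ii) For every $m$ and $\theta$, the function $U_p+\mathcal U_m(\theta+t\,\Omega|_{J_m})$ is a breather over $p$.*

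*(iii) For all $m$, $\theta$ and $j\ge0$,*

$$
|\partial_\xi^j\mathcal U_m(\theta)|\le C_jL^{-1}e^{-m/4}\exp\big(-\tfrac15\log^{3/2}\langle\xi\rangle\big).\tag{1.5}
$$

*The constants $C_j$ are independent of $L$, $m$ and $\theta$.*

No smallness is required of $p^0$, and its two limiting depths may differ.

**Corollary 2.** *Fix an integer $l\ge0$.*

*(a) For every positive $T\notin2\pi\mathbb N$, every $q>1$ and every $\delta>0$, there is a smooth solution of minimal period $T$ with $\sup_t\|(h-1,u,v)\|_{W^{l,q}\cap H^l}<\delta$.*

*(b) Among the equilibria with $p-1/\gamma\in H^{l+1}$, there is an $H^{l+1}$-dense set with the following property. Every neighborhood of $U_p$ in $U_p+\mathcal S(\mathbb R)^3$ contains invariant tori of breathers over $p$ of each dimension $1,2,\dots,\infty$. In particular, these equilibria are not asymptotically stable, even under Schwartz perturbations which preserve the potential vorticity.*

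**Remark 1.** The particle position $x(t,\xi)$ is a function on the same torus; see (2.1) below. The solutions are therefore periodic, quasi-periodic or almost periodic in Eulerian variables as well. In (a), the potential vorticity can be taken uniformly close to $1$, hence positive.

**Remark 2.** If $J$ is finite and (1.3) holds with a negative power of $|n|$ on the right, then (1.4) improves to $C_j\langle\xi\rangle^{-1}\log^{C_j}\langle\xi\rangle$. This includes the periodic case.

Breathers also exist far from equilibrium, with any Froude number and any ratio of maximal to minimal depth.

**Theorem 3.** *Let $\gamma>1$ and $0<T<2\pi$. Let $h_*>0$ and $u_*$ be real analytic $T$-periodic functions, with $h_*$ even and $u_*$ odd. Then (1.2) has a smooth $T$-periodic solution with $\inf h>0$, with $(h-1,u,v)\in C(\mathbb R;H^l)$ for every $l$, and with*

$$h(t,0)=h_*(t),\qquad u(t,0)=u_*(t).$$

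For compactly supported data, the class studied in [3], the construction shows that the adjustment time is not bounded by any power of the width of the potential vorticity anomaly.

**Theorem 4.** *Fix a positive $T\notin2\pi\mathbb N$, an integer $l\ge2$ and $\delta>0$, and put $T_L=\exp(\frac19\log^{3/2}L)$. There is $c>0$ such that, for arbitrarily large $L$, one can find data $(h_0-1,u_0,v_0)\in C_c^\infty$ with the following properties.*

*(i) Their norm is less than $\delta$ in $H^l(\mathbb R)$ and less than $1/T_L$ in $H^l(|\xi|>L)$, and $\omega_0=1$ for $|\xi|>L$.*

*(ii) For $0\le t\le T_L$ the solution is smooth, and $h(t,0)$ is $T$-periodic with oscillation at least $c$.*

The last theorem shows that the exponent $-1$ in (1.4) cannot be improved.

**Theorem 5.** *Let $p$ be an equilibrium such that*

$$
|p'(\xi)|\le\beta(\xi)+o(1/|\xi|)\quad\text{as }|\xi|\to\infty,\qquad\text{with }\beta\in L^1(\mathbb R).\tag{1.6}
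$$

*(i) There is no breather over $p$, of any size, with a period $T<2\pi$.*

*(ii) There is $\varepsilon_1>0$ such that no breather over $p$ satisfies $|h-1/V(p)|\le\varepsilon_1\langle\xi\rangle^{-2}$ everywhere.*

**Remark 3.** Theorem 5 agrees with the conclusion of [22] for localized fronts. Theorem 1 shows that finite energy and smallness cannot replace localization there. We do not decide whether all large solutions adjust when $\omega_0-1$ has compact support.

The construction treats $\xi$ as the evolution variable, as in spatial dynamics [9]. We use solutions with even pressure and odd velocity, the symmetry class used for gas dynamics by Temple and Young [21]. The equilibrium then serves as a control. A weak oscillation of $p$ with wave number $2k$, which we call a grating, damps a standing wave of wave number $k$. This is the mechanism of von Neumann and Wigner [14]. Naboko [13] and Simon [19] used it to produce dense embedded eigenvalues of linear operators, and our treatment of one frequency at a time is close to that of Jitomirskaya and Liu [7]. Theorem 5 is a nonlinear counterpart of Kato's theorem [8] on the absence of such eigenvalues.

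Three further difficulties arise here. All harmonics of infinitely many nonlinear solutions must be trapped by the same $p$. The nonlinearity loses a derivative. Finally, the harmonics can be dense, so that each grating amplifies some of them, while those just below the inertial frequency $1$ carry information backward in $\xi$ over long distances. We handle these together by a feedback law whose damping rate equals its largest amplification rate, and by the weight (2.7), which is adapted to this equality.

Section 2 introduces the Fourier modes and the weights. Section 3 proves Theorem 1, Corollary 2 and Theorem 4. Theorems 3 and 5 are proved in Sections 4 and 5. The appendix contains two facts about linear ordinary differential equations.

## 2. Fourier Modes and Their Basic Estimates

Given an equilibrium $p$, write

$$
P=p+r,\qquad u=\partial_tw,\qquad v=p'-w,\qquad x=\int_0^\xi V(p)\,d\xi'+w.\tag{2.1}
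$$

Direct substitution shows that solutions of (1.2) with $\omega_0=V(p)+p''$ correspond exactly to solutions of

$$
\partial_\xi w=V(p+r)-V(p),\qquad \partial_\xi r=-\partial_t^2w-w.\tag{2.2}
$$

### 2.1. Dynamics of the modes

Let $\mathcal I$ be the countable set of pairs $\alpha=(m,n)$, where $n$ is an integer vector with finite support in $J_m$. Define

$$
\nu_\alpha=n\cdot\Omega,\qquad k_\alpha=|\nu_\alpha^2-1|^{1/2},\qquad\lambda_\alpha=m+|n|^{1/2}.
$$

Then $|\nu_\alpha|\le C\lambda_\alpha^2$ and $\sum_\alpha e^{-\lambda_\alpha}<\infty$. Indices with the same $m$ are added by $(m,n)+(m,n')=(m,n+n')$. Convolution in $n$, for each $m$ separately, makes $\ell^1(\mathcal I)$ a Banach algebra.

We seek the $m$th family of solutions in the form

$$
(r,w)=\sum_n\big(r_{(m,n)},w_{(m,n)}\big)(\xi)\,e^{in\cdot(\theta+t\Omega)},\tag{2.3}
$$

with coefficients which are real and even in $n$. Put $s=\sqrt{-V'(p)}=(\gamma p)^{-(\gamma+1)/(2\gamma)}$. Then (2.2) becomes

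$$
w_\alpha'=-s^2r_\alpha+f_\alpha,\qquad r_\alpha'=(\nu_\alpha^2-1)w_\alpha,\qquad f=\sum_{j\ge2}\frac{V^{(j)}(p)}{j!}\,r^{*j}.\tag{2.4}
$$

We use the travel time $y=\int_0^\xi s\,d\xi'$ and denote $d/dy$ by a dot. Prescribing $s$ as a function of $y$ determines $\xi=\int_0^y s^{-1}dy'$, and hence $p(\xi)$.

We call $\alpha$ *propagating* if $\nu_\alpha>1$ and *evanescent* if $|\nu_\alpha|<1$. The remaining modes are determined by evenness. For a propagating mode, set $z_\alpha=s^{1/2}r_\alpha+ik_\alpha s^{-1/2}w_\alpha$. Its two equations in (2.4) are equivalent to

$$
\dot z_\alpha=-ik_\alpha z_\alpha+\frac{\dot s}{2s}\,\overline{z_\alpha}+ik_\alpha s^{-3/2}f_\alpha.\tag{2.5}
$$

Let $\mathcal P_N$ be the set of propagating modes with $\lambda_\alpha\le N$. There are numbers $N\le D_N\le Ce^{2\sqrt N}$ such that

$$
\#\mathcal P_N\le D_N,\qquad D_N^{-1}\le k_\alpha\le D_N\ \ (\lambda_\alpha\le N),\qquad |k_\alpha-k_{\alpha'}|\ge D_N^{-1}\ \ (\alpha\ne\alpha'\text{ in }\mathcal P_N).\tag{2.6}
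$$

Indeed, $\lambda_\alpha\le N$ gives $m\le N$ and $|n|\le N^2$, which yields the count. Distinct propagating modes have distinct vectors $n$, since the $J_m$ are disjoint. The lower bounds then follow from (1.3), because $k_\alpha\ge\big||\nu_\alpha|-1\big|$ and, for propagating modes, $|k_\alpha-k_{\alpha'}|\ge|\nu_\alpha-\nu_{\alpha'}|$. In the setting of Remark 2 one can take $D_N=CN^C$.

### 2.2. The weights

Put

$$
\phi(y)=(\log_+|y|)^{3/2},\qquad y_N=\exp(N^{2/3}),
$$

so that $\phi(y_N)=N$. The integral $I=\int_0^\infty e^{-\phi/4}dy$ is finite. Fix $\rho>0$ and define

$$
\sigma(y)=2\rho-\frac\rho I\int_0^{|y|}e^{-\phi(y')/4}dy'\in[\rho,2\rho].
$$

This is a decreasing radius of analyticity in time, as in proofs of the Cauchy–Kowalevski theorem. The weights are

$$
W_\alpha=e^{\sigma|\nu_\alpha|+\psi_\alpha},\qquad
\psi_\alpha=\tfrac34\lambda_\alpha+\tfrac14|\lambda_\alpha-\phi|=\max\Big\{\lambda_\alpha-\frac\phi4,\ \frac{\lambda_\alpha}2+\frac\phi4\Big\}.\tag{2.7}
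$$

They allow the mode $\alpha$ to grow until $\phi$ reaches $\lambda_\alpha$, and require it to decay afterwards.

**Lemma 6.** *(a) For indices with the same $m$, one has $W_{\alpha+\alpha'}\le e^{-\phi/4}W_\alpha W_{\alpha'}$.*

*(b) For every $c>0$ there is $C$ such that, for all evanescent $\alpha$ and all $y$,*

$$
k_\alpha\int_{\mathbb R}e^{-ck_\alpha|y-y'|}\,\frac{W_\alpha(y)}{W_\alpha(y')}\,e^{-\phi(y')/4}\,dy'\le C.
$$

**Proof.** (a) Suppose $\lambda_{\alpha'}\le\lambda_\alpha$. Since $\sqrt{a+b}\le\sqrt a+\frac12\sqrt b$ for $0\le b\le a$, we have $\lambda_{\alpha+\alpha'}\le\lambda_\alpha+\frac12\lambda_{\alpha'}$. As a function of $\lambda$, the exponent $\psi$ is increasing and $1$-Lipschitz. Therefore

$$
\psi_{\alpha+\alpha'}\le\psi_\alpha+\tfrac12\lambda_{\alpha'}\le\psi_\alpha+\psi_{\alpha'}-\phi/4.
$$

The triangle inequality for $\nu$ finishes the proof of (a).

(b) Let $\phi_\alpha=\max(\lambda_\alpha,\phi)$. The identity $|a-b|=\max(a,b)-\min(a,b)$ gives

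$$
4\big(\psi_\alpha(y)-\psi_\alpha(y')\big)\le\phi_\alpha(y)-\phi_\alpha(y')+\phi(y').
$$

The Lipschitz constant of $\phi_\alpha$ is $\frac32\lambda_\alpha^{1/3}\exp(-\lambda_\alpha^{2/3})$. By (2.6), this is at most $2ck_\alpha$ for all but finitely many $\alpha$. For the remaining indices we use that $\dot\phi$ is bounded and tends to zero at infinity. Thus, uniformly in $\alpha$,

$$
\phi_\alpha(y)-\phi_\alpha(y')\le2ck_\alpha|y-y'|+C.
$$

Also $0\le\sigma|\nu_\alpha|\le2\rho$. The integrand in (b) is therefore at most $Ce^{-ck_\alpha|y-y'|/2}$. ∎

## 3. Construction of Breathers

Let $s^0(y)$ be the function $s$ associated with $p^0$, expressed in its own travel time. We take

$$
s=s^0e^{2g},\qquad |g|\le1,\qquad g=0\ \text{ for }|y|\le y_{N_0}.\tag{3.1}
$$

Here $N_0$ is so large that $s^0$ is constant on each component of $|y|\ge y_{N_0}$. On this set $\dot s/(2s)=\dot g$. All the resulting functions $p$ take values in one compact set $K\subset(0,\infty)$.

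### 3.1. A feedback law for the linear equation

We call $[y_N,y_{N+1}]$ the $N$th stage. Let $S_k(y,y')$ be the real-linear propagator of $\dot z=-ikz+\dot g\,\bar z$.

**Lemma 7.** *For all sufficiently large $N$ and all $\eta>0$, there is a continuous map*

$$
\mathbb C^{\mathcal P_N}\ni(z_\alpha)\longmapsto g\in C^\infty([y_N,y_{N+1}])
$$

*such that $g$ vanishes near the endpoints, $|g|\le1$, and*

$$
|g^{(j)}|\le C_jD_N^{j+3}/y_N\qquad(j\ge0),\tag{3.2}
$$

$$
\|S_k(y,y')\|\le e^{1/4+N^{-2}}\qquad(k>0,\ \ y_N\le y'\le y\le y_{N+1}),\tag{3.3}
$$

$$
|S_{k_\alpha}(y_{N+1},y_N)z_\alpha|\le e^{-1/4+N^{-2}}|z_\alpha|+2\eta\qquad(\alpha\in\mathcal P_N).\tag{3.4}
$$

*The constants $C_j$ and the lower bound on $N$ do not depend on $\eta$ or $(z_\alpha)$.*

**Proof.** Write $D=D_N$. Divide the stage into equal cells, one for each $\alpha\in\mathcal P_N$. Since $y_{N+1}-y_N\ge y_N/N$, their length satisfies $\ell\ge y_N/D^2$. Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$.

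Translate the cell of $\alpha$ to $[0,\ell]$, put $\kappa=k_\alpha$, and set there

$$
g(y)=\frac1{4\kappa\ell}\,\chi(y/\ell)\operatorname{Re}\big(i\vartheta e^{-2i\kappa y}\big),\qquad \vartheta=-\frac{z_*^2}{\max(|z_*|,\eta)^2}.
$$

Here $z_*$ is the value obtained by propagating $z_\alpha$ with $S_\kappa$ through the preceding cells. This defines $g$ cell by cell, continuously in $(z_\alpha)$. Since $|\vartheta|\le1$, (2.6) gives (3.2), and $|g|\le1$ for large $N$.

Fix any $k>0$. In this cell, $\zeta=e^{iky}z$ satisfies $\dot\zeta=\dot g\,e^{2iky}\bar\zeta$. Write

$$
\dot g\,e^{2iky}=b+\dot B,\qquad b=\frac\vartheta{4\ell}\chi(y/\ell)e^{2i(k-\kappa)y},\qquad B(0)=0.
$$

Then

$$
\dot B=\frac{\bar\vartheta}{4\ell}\chi(y/\ell)e^{2i(k+\kappa)y}+O\Big(\frac1{\kappa\ell^2}\Big).
$$

Thus $\|\dot B\|_{L^1}\le C$, and integration by parts gives $|B|\le CD/\ell$. By Proposition 11, the propagator for $\zeta$ differs by at most $CD/\ell$ from that of

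$$
\dot\zeta=b\,\bar\zeta.\tag{3.5}
$$

This has three consequences within the cell.

1. Since $\|b\|_{L^1}\le1/4$, we always have $\|S_k\|\le e^{1/4}(1+CD/\ell)$.
2. If $|k-\kappa|\ge1/(2D)$, the primitive of $b$ is also $O(D/\ell)$. Absorbing $b$ into $\dot B$ gives $\|S_k\|\le1+CD/\ell$.
3. If $k=\kappa$ and $|z_*|\ge\eta$, the solution of (3.5) starting at $z_*$ is $z_*\exp(-\frac14\int_0^{y/\ell}\chi)$. The cell therefore multiplies $|z_*|$ by at most $e^{-1/4}(1+CD/\ell)$.

By (2.6), for each $k$ the second statement applies to all cells except at most one. Moreover,

$$
(1+CD/\ell)^D\le\exp(CD^4/y_N)\le\exp(N^{-2})
$$

for large $N$. This proves (3.3), and it proves (3.4) when $|z_*|\ge\eta$. If $|z_*|<\eta$, apply (3.3) from the beginning of the cell of $\alpha$. ∎

### 3.2. The nonlinear problem

**Proposition 8.** *Fix $\rho>0$ and a sufficiently large $N_0$. There are $\varepsilon_0,C_*>0$ with the following property. Let real numbers $r^0_\alpha,w^0_\alpha$ be given for the propagating modes, with*

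$$
\sum_{\nu_\alpha>1}e^{2\rho\nu_\alpha+\lambda_\alpha}\big(|r^0_\alpha|+k_\alpha|w^0_\alpha|\big)\le\varepsilon,\qquad0<\varepsilon\le\varepsilon_0.\tag{3.6}
$$

*Then there are a smooth $g$ as in (3.1) and a solution of (2.4), real and even in $n$, which takes these values at $y=0$ and satisfies*

$$
\sum_{\alpha\in\mathcal I}\sup_y\,W_\alpha\big(|r_\alpha|+k_\alpha|w_\alpha|\big)\le C_*\varepsilon.\tag{3.7}
$$

*For each $N\ge N_0$, the function $g$ vanishes near $\pm y_N$ and satisfies (3.2) on $y_N\le|y|\le y_{N+1}$.*

**Proof.** Constants in this proof may depend on $N_0$ and $\rho$.

*Step 1. Definition of a map.* Let $R\in\ell^1(\mathcal I)$ be small, nonnegative and even in $n$. It will be chosen in Step 4. Let $\mathcal K$ be the set of families $(\tilde r_\alpha)$ of real continuous functions of $y$, even in $n$, such that $W_\alpha|\tilde r_\alpha|\le R_\alpha$. This is a closed convex subset of the Fréchet space $C(\mathbb R)^{\mathcal I}$, with the topology of locally uniform convergence of each component.

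Choose $C_1$ with $|V^{(j)}|/j!\le C_1^j$ on $K$ for all $j\ge2$. Given $\tilde r\in\mathcal K$, form $f$ as in (2.4), with $\tilde r$ in place of $r$. Whatever value $p(y)\in K$ is used, Lemma 6(a) gives

$$
W_\alpha|f_\alpha|\le F_\alpha e^{-\phi/4},\qquad F:=\sum_{j\ge2}C_1^jR^{*j}.\tag{3.8}
$$

Solve (2.5) on $[0,y_{N_0}]$ with the prescribed data. Once the solution has reached $y_N$, choose $g$ on the $N$th stage by applying Lemma 7 to $(z_\alpha(y_N))_{\alpha\in\mathcal P_N}$, with $\eta=\varepsilon e^{-N^3}$. This determines $p$ and $f$ on that stage, and we solve (2.5) across it for every propagating mode. Proceed in the same way for $y<0$, using the symmetry $(y,w)\mapsto(-y,-w)$.

Now $p$ and $f$ are defined on the whole line. For each evanescent mode, take the unique bounded solution of its two linear equations in (2.4), given by Proposition 10. Denote the resulting family by $(r,w)$, and put $\Phi(\tilde r)=r$.

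*Step 2. Propagating modes.* It suffices to consider $y\ge0$. Put $Z=e^{\psi_\alpha}|z_\alpha|$.

If $N+1\le\lambda_\alpha$, then $\psi_\alpha$ decreases by $1/4$ across the $N$th stage, and we use (3.3). If $N\ge\lambda_\alpha$, it increases by $1/4$, it is at most $N$ on the stage, and we use (3.4). In both cases Duhamel's formula gives

$$
Z(y_{N+1})\le e^{N^{-2}}Z(y_N)+C\nu_\alpha\int_{y_N}^{y_{N+1}}e^{\psi_\alpha}|f_\alpha|\,dy+2\varepsilon e^{N-N^3}\mathbf 1_{N\ge\lambda_\alpha}.
$$

At most one stage falls under neither case, and there the same inequality holds with an extra factor $e^{1/2}$. On $[0,y_{N_0}]$, and on any part of a stage, the propagator and the variation of $\psi_\alpha$ are bounded uniformly in $\alpha$. Since $\sum N^{-2}<\infty$, iteration yields

$$
Z(y)\le C\Big(Z(0)+\nu_\alpha\int_0^ye^{\psi_\alpha}|f_\alpha|\,dy'+\varepsilon\sum_{N\ge\lambda_\alpha}e^{N-N^3}\Big).
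$$

Multiply by $e^{\sigma(y)\nu_\alpha}$. Since $\nu_\alpha\le C\lambda_\alpha^2$, the last term contributes at most $C\varepsilon e^{-\lambda_\alpha}$. By (3.8) and $\dot\sigma=-(\rho/I)e^{-\phi/4}$, the integral term is controlled by

$$
F_\alpha\,\nu_\alpha\int_0^ye^{(\sigma(y)-\sigma(y'))\nu_\alpha}e^{-\phi(y')/4}\,dy'\le\frac I\rho F_\alpha.
$$

Let $d_\alpha$ be the summand in (3.6), extended evenly in $n$ and by zero to the evanescent modes. We have proved

$$
\sup_yW_\alpha\big(|r_\alpha|+k_\alpha|w_\alpha|\big)\le C_2\big(d_\alpha+\varepsilon e^{-\lambda_\alpha}+F_\alpha\big),\tag{3.9}
$$

where $C_2$ does not depend on $\alpha$, $\varepsilon$, $R$ or $\tilde r$.

*Step 3. Evanescent modes.* The change of variable between $\xi$ and $y$ is uniformly bi-Lipschitz. Hence Proposition 10 gives

$$
(|r_\alpha|+k_\alpha|w_\alpha|)(y)\le Ck_\alpha\int_{\mathbb R} e^{-ck_\alpha|y-y'|}|f_\alpha(y')|\,dy'.
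$$

By (3.8) and Lemma 6(b), estimate (3.9) holds for these modes too, after enlarging $C_2$.

*Step 4. The fixed point.* For small $\varepsilon_0$, the contraction principle in the Banach algebra $\ell^1(\mathcal I)$ gives a nonnegative even solution of

$$
R=C_2\Big(d+\varepsilon e^{-\lambda}+\sum_{j\ge2}C_1^jR^{*j}\Big),\qquad\|R\|_{\ell^1}\le C_*\varepsilon\le\frac1{2C_1}.
$$

With this $R$, estimate (3.9) says that $\Phi(\mathcal K)\subset\mathcal K$. For each $\alpha$, the derivative $\dot r_\alpha=(\nu_\alpha^2-1)w_\alpha/s$ is bounded uniformly in $\tilde r$. By the Arzelà–Ascoli theorem and a diagonal argument, $\Phi(\mathcal K)$ is relatively compact.

To check continuity, take a convergent sequence in $\mathcal K$. By dominated convergence, with majorants $C_1^jR^{*j}$, each $f_\alpha$ converges locally uniformly as a function of $(y,p)\in\mathbb R\times K$. Induction over the stages, using the continuity in Lemma 7, shows that $g$ converges in $C^\infty_{\rm loc}$ and that each propagating mode converges locally uniformly. For an evanescent mode, the pairs $(r_\alpha,w_\alpha)$ are uniformly bounded and equicontinuous. Every subsequential limit is a bounded solution of the limiting equations, and that solution is unique. Hence $\Phi$ is continuous.

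By the Schauder–Tychonoff theorem, a continuous self-map of a nonempty closed convex subset of a Fréchet space has a fixed point if its image is relatively compact. A fixed point of $\Phi$ solves (2.4), and (3.9) gives (3.7). ∎

### 3.3. Invariant tori

**Proof of Theorem 1.** Take $\rho=1$, and choose $N_0$ so large that $|y|\le y_{N_0}$ covers $|\xi|\le L$. Apply Proposition 8 with $r^0_\alpha\ne0$ for every propagating mode. Choose $\varepsilon$ so small that $C_*\varepsilon\le\min\{L^{-1},\frac12\min K\}$.

We have $p=p^0$ for $|y|\le y_{N_0}$. Elsewhere $p^0$ is locally constant and $p=p^0e^{-4\gamma g/(\gamma+1)}$. Since $\partial_\xi=s\,\partial_y$, estimate (3.2) gives

$$
|\partial_\xi^j(p-p^0)|\le C_jD_N^{j+3}/y_N\qquad\text{for }y_N\le|y|\le y_{N+1}.
$$

On this set $\langle\xi\rangle$ is comparable to $y_N$, and $\sqrt N=\log^{3/4}y_N$. This proves (i) and Remark 2.

Next, $W_\alpha\ge e^{\lambda_\alpha/2+\phi/4}$. By (2.6), we also have $(1+|\nu_\alpha|)^j(1+k_\alpha^{-1})\le C_je^{\lambda_\alpha/4}$. Therefore (3.7) implies

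$$
\sum_n(1+|n\cdot\Omega|)^j\big(|r_{(m,n)}|+|w_{(m,n)}|\big)\le C_jL^{-1}e^{-m/4}e^{-\phi/4}.
$$

The series (2.3) converge uniformly with all time derivatives, and $|r|\le p/2$. Summing the integrated form of (2.4) shows that they solve (2.2). Differentiating (2.2) repeatedly, and using that all derivatives of $p$ are bounded, gives the same bound for all mixed derivatives of $r$ and $w$.

Define $\mathcal U_m(\theta)$ to be the value of $(h,u,v)-U_p$ at $t=0$. The bounds just proved give (1.5). The map is continuous in the uniform norm and bounded in every Schwartz seminorm, so it is continuous into $\mathcal S(\mathbb R)^3$. Its restriction to a line $\theta+t\Omega|_{J_m}$ is thus almost periodic.

Finally, suppose $\mathcal U_m(\theta)=\mathcal U_m(\theta')$. The two solutions coincide, by uniqueness of classical solutions. The frequencies $n\cdot\Omega$ are distinct, so comparison of the Fourier coefficients of $r(t,0)$ gives $e^{in\cdot\theta}=e^{in\cdot\theta'}$ whenever $n\cdot\Omega>1$. Taking for $n$ two consecutive large multiples of each coordinate vector gives $\theta=\theta'$. Thus $\mathcal U_m$ is injective, and the solutions are nonstationary. ∎

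**Proof of Corollary 2.** The right side of (1.4) belongs to $L^q$ for every $q>1$. Hence $p-p^0\to0$ in every $W^{l,q}$ as $L\to\infty$. For (a), take $p^0=1/\gamma$ and the single frequency $2\pi/T$. For (b), first approximate the given equilibrium by one which equals $1/\gamma$ outside a compact set. Then take $J=\mathbb N$, with a partition in which each cardinality $1,2,\dots,\infty$ occurs infinitely often. By (1.5), the tori converge to $U_p$ as $m\to\infty$. ∎

### 3.4. Compactly supported data

**Proof of Theorem 4.** Take $p^0=1/\gamma$ and $\Omega=2\pi/T$. Let $N_1$ be much larger than $N_0$, and put $Y=e^{N_1/8}$ and $L=e^2y_{N_1}$. Then $L=o(Y)$ and $T_L=o(Y)$. Repeat the proof of Proposition 8 with three changes:

- set $g=0$ for $|y|\ge y_{N_1}$;
- replace $\phi$ by $\min(\phi,N_1)$;
- multiply $f$ by a continuous cutoff with values in $[0,1]$, equal to $1$ for $|y|\le Y$ and to $0$ for $|y|\ge2Y$, and insert the same cutoff in the integrals defining $I$ and $\sigma$.

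The number $I$ stays bounded, and the proof of Lemma 6 is unchanged. Beyond $y_{N_1}$, the propagator is an isometry and $\psi_\alpha$ is constant. Hence $\varepsilon_0$ and $C_*$ are independent of $N_1$.

Fix nonzero data in (3.6), independent of $N_1$. Since $|y-\xi|\le CL$, we obtain a $T$-periodic solution of (2.2) on $|\xi|\le Y/2$. For $L\le|\xi|\le Y/2$, the functions $r$, $w$ and all their derivatives are $O(Y^{-2})$.

Let $\tilde w(\xi)=\chi_0(\xi/Y)w(0,\xi)$, where $\chi_0\in C_c^\infty(-\frac12,\frac12)$ equals $1$ on $[-\frac14,\frac14]$. Take the data

$$
1/h_0=V(p)+\tilde w',\qquad u_0=0,\qquad v_0=p'-\tilde w.
$$

They agree with the periodic solution for $|\xi|\le Y/4$. For $|\xi|>L$ we have $\omega_0=1$, and the $H^l$ norm there is $O(Y^{-3/2})$. The full norm is less than $\delta$ if we choose $N_0$ large, then $\varepsilon$ small, and then $N_1$ large. This proves (i).

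Extend the part of the data in $|\xi|>L$ smoothly to the line, with $H^2$ norm $O(Y^{-3/2})$. System (1.2) is symmetric hyperbolic in $(P,u,v)$, and its Coriolis term is skew. The standard $H^2$ energy estimate [12] therefore gives a smooth solution from the extended data for a time $cY^{3/2}$. By finite propagation speed, it agrees with the periodic solution near $|\xi|=Y/8$ for $0\le t\le Y/20$. Gluing the two solutions there proves (ii). The oscillation of $h(t,0)$ is bounded below because the prescribed Fourier coefficients $r^0_\alpha$, which we take not all zero, are fixed. ∎

## 4. Breathers of Large Amplitude

Let $\mathcal M$ denote the time mean. If $r$ and $w$ have mean zero and solve

$$
\partial_\xi w=V(p+r)-\mathcal MV(p+r),\qquad\partial_\xi r=-\partial_t^2w-w,\tag{4.1}
$$

then $(P,u,v)=(p+r,\partial_tw,p'-w)$ again solves (1.2). Now $p$ is the mean pressure.

For a single frequency $\Omega=2\pi/T>1$, the only evanescent mode is $n=0$. Replacing its forcing by zero preserves (3.8) and makes this mode vanish. Thus Proposition 8, and the regularity proved in Section 3.3, hold for (4.1) as well. We shall use them on half-lines.

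**Proof of Theorem 3.** Put $P_*=h_*^\gamma/\gamma$, $p_*=\mathcal MP_*$ and $r_*=P_*-p_*$. Let $w_*$ be the primitive of $u_*$ with mean zero. We first raise the mean pressure until these data are relatively small, then damp them, and finally bring the mean pressure to $1/\gamma$.

Let $X_\sigma$ be the algebra of real even $T$-periodic functions with norm $\|f\|_\sigma=\sum_ne^{\sigma|n\Omega|}|f_n|$. Let $\Lambda$ be the Fourier multiplier equal to $(n^2\Omega^2-1)^{1/2}$ for $n\ne0$ and to $0$ for $n=0$. Choose $\sigma_0$ so that $P_*$ and $w_*$ are holomorphic near $|\operatorname{Im}t|\le2\sigma_0$, with $\operatorname{Re}P_*>0$ there. With $\rho=\sigma_0/10$, the sum in (3.6) is at most $C\|(r,\Lambda w)\|_{\sigma_0/4}$.

*Step 1. Scaling.* If $(p,r,w)$ solves (4.1), then so does

$$
\big(Ap,\ Ar,\ A^{\frac{\gamma-1}{2\gamma}}w\big)\big(t,A^{-\frac{\gamma+1}{2\gamma}}\xi\big).
$$

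Since $\gamma>1$, we can fix $A>1$ so large that $(A^{-1}r_*,A^{-\frac{\gamma-1}{2\gamma}}w_*)$ satisfies (3.6) with $\varepsilon=\varepsilon_0/2$, for the constant equilibrium $p^0=p_*$. Consequently, all mean zero data $(r,\Lambda w)$ sufficiently close to $(r_*,\Lambda w_*)$ in $X_{\sigma_0/4}$ can be continued to a half-line, with $p=Ap_*$ near its endpoint.

*Step 2. Raising the mean pressure.* We use the Nirenberg–Nishida theorem [15, 16] in the following form. Suppose that, for $0<\sigma'<\sigma<\sigma_0$, the map $G(\xi,Z)$ is continuous from $[-1,1]\times\{\|Z\|_\sigma<a\}$ to $X_{\sigma'}^2$, and that

$$
\|G(\xi,Z)-G(\xi,Z')\|_{\sigma'}\le\frac{C\|Z-Z'\|_\sigma}{\sigma-\sigma'},\qquad\|G(\xi,0)\|_\sigma\le\frac C{\sigma_0-\sigma}.
$$

Then $\partial_\xi Z=G(\xi,Z)$, $Z(0)=0$, has a solution with $\|Z\|_\sigma<a$ for $|\xi|<c(\sigma_0-\sigma)$. The constant $c$ depends only on $a$, $C$ and $\sigma_0$.

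System (4.1) reads

$$
\partial_\xi r=\Lambda(\Lambda w),\qquad\partial_\xi(\Lambda w)=\Lambda V(p+r).
$$

Cauchy's estimates give $\|V^{(j)}(p+r_*)/j!\|_{\sigma_0}\le C^{j+1}$, uniformly for $p\in[p_*,Ap_*]$. Hence the theorem applies to $Z=(r-r_*,\Lambda w-\Lambda w_*)$, uniformly over all smooth $p(\xi)$ with values in this interval. By the equation, $\|Z(\xi)\|_{\sigma_0/4}\le C|\xi|$ on a fixed neighborhood of $0$.

Choose such a $p$ with $p(0)=p_*$ and $p=Ap_*$ for $|\xi|\ge\delta/2$. For small $\delta$, Step 1 continues the solution from $\xi=\delta$ to $[\delta,\infty)$.

*Step 3. Restoring the mean pressure.* By (3.7), the continuation satisfies $\|(r,\Lambda w)\|_\rho\to0$ as $\xi\to\infty$. Also, $p=Ap_*$ near the end of every stage.

Fix an equilibrium $p^0$ equal to $Ap_*$ on $(-\infty,1]$ and to $1/\gamma$ on $[2,\infty)$. At the end of a sufficiently late stage, the data satisfy (3.6) for this $p^0$, with $\rho/4$ in place of $\rho$. From that point on, replace the solution by the one given by Proposition 8.

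The half-line $\xi\le-\delta$ is treated by reflection. Near each junction $p$ is constant and the Cauchy data agree, so (4.1) shows that the glued solution is smooth. The estimates of Section 3.3 give $\inf h>0$ and $(h-1,u,v)\in C(\mathbb R;H^l)$ for all $l$. ∎

## 5. Momentum Flux and Nonexistence of Breathers

**Lemma 9.** *Let $p$ satisfy (1.6), and let $(r,w)$ solve (2.2) or (4.1), with $p$ and $p+r$ in a compact set $K\subset(0,\infty)$. Suppose that $r$, $w$ and $\partial_tw$ are almost periodic in $t$ with values in $C_b^1\cap L^2$. If*

$$
\mathcal M\big(w^2-(\partial_tw)^2\big)\le A/\langle\xi\rangle
$$

*for some $A\ge0$, then $\mathcal M(r^2)\le CA$, where $C$ depends only on $p$ and $K$.*

**Proof.** Put $Q(p,r)=\int_0^r\big(V(p)-V(p+r')\big)dr'$. Then $Q$ is comparable to $r^2$, and $|\partial_pQ|\le Cr^2$. The function

$$
\mathcal F(\xi)=\mathcal M\Big(\tfrac12(\partial_tw)^2-\tfrac12w^2+Q(p,r)\Big)
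$$

belongs to $L^1(\mathbb R)$. Integrating by parts in $t$ and using the equation for $r$, we find

$$
\mathcal F'=\mathcal M\Big(\partial_\xi r\,\big(\partial_\xi w+V(p)-V(p+r)\big)\Big)+p'\,\mathcal M(\partial_pQ).
$$

The first term vanishes for (2.2). It also vanishes for (4.1), because then the inner bracket is independent of $t$ and $\mathcal M(\partial_\xi r)=0$. Hence

$$
c\,\mathcal M(r^2)\le\mathcal F+A/\langle\xi\rangle,\qquad|\mathcal F'|\le C_0|p'|\big(\mathcal F+A/\langle\xi\rangle\big).
$$

For $\xi\ge0$, set $E(\xi)=\exp(C_0\int_0^\xi|p'|)$. By (1.6), we have $1\le E\le C\langle\xi\rangle^{1/2}$. Moreover, $(E\mathcal F)'\ge-AE'/\langle\xi\rangle$. Since $\mathcal F$ is integrable, $E\mathcal F$ tends to zero along a sequence going to infinity. Therefore

$$
E\mathcal F\le A\int_0^\infty\frac{E'}{\langle\xi\rangle}\,d\xi\le A\int_0^\infty\frac E{\langle\xi\rangle^2}\,d\xi\le CA.
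$$

This proves the claim for $\xi\ge0$. The other half-line is treated in the same way. ∎

**Proof of Theorem 5.** Let $(r,w)$ be the solution of (2.2) associated with a breather. Put $f=V(p+r)-V(p)-V'(p)r$, so that $|f|\le Cr^2$. The Fourier–Bohr coefficients $r_\nu,w_\nu$ are bounded in $\xi$ and satisfy the first two equations of (2.4), with forcing $f_\nu$.

(i) The mean $f_0$ belongs to $L^1$. By Proposition 10 with $k=1$, so does $r_0'=-w_0$. Thus the mean pressure $p+r_0$ also satisfies (1.6). With this mean pressure, the pair $(r-r_0,w-w_0)$ solves (4.1).

Since $T<2\pi$, Wirtinger's inequality allows us to take $A=0$ in Lemma 9. Hence $r=r_0$. Then $w-w_0$ is independent of $\xi$ and square integrable, so it vanishes. The solution is stationary, a contradiction.

(ii) Put $\mu=\sup_\xi\mathcal M(r^2)$. For $|\nu|<1$ and $k=\sqrt{1-\nu^2}$, Proposition 10 and the Cauchy–Schwarz inequality give

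$$
k^2|w_\nu(\xi)|^2\le Ck\int e^{-ck|\xi-\xi'|}|f_\nu(\xi')|^2d\xi'\le C\int\frac{|f_\nu(\xi')|^2}{\langle\xi-\xi'\rangle}\,d\xi'.
$$

By Parseval's identity and the bound $|r|\le C\varepsilon_1\langle\xi\rangle^{-2}$,

$$
\mathcal M\big(w^2-(\partial_tw)^2\big)\le\sum_{|\nu|<1}(1-\nu^2)|w_\nu|^2\le\frac C{\langle\xi\rangle}\int\langle\xi'\rangle\,\mathcal M(r^4)\,d\xi'\le\frac{C\varepsilon_1^2\mu}{\langle\xi\rangle}.
$$

Lemma 9 now gives $\mu\le C\varepsilon_1^2\mu$. For small $\varepsilon_1$ the constant depends only on $p$, so $\mu=0$. Hence $r=0$, and (2.2) together with $w\in L^2$ gives $w=0$. This is again a contradiction. ∎

## Appendix A. Two Facts about Linear Equations

**Proposition 10.** *Let $s$ be continuous with $0<c\le s\le c^{-1}$, let $0<k\le1$, and let $f$ be bounded and continuous. The system $w'=-s^2r+f$, $r'=-k^2w$ has a unique bounded solution on $\mathbb R$, and*

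$$
|r(\xi)|+k|w(\xi)|\le C(c)\,k\int_{\mathbb R}e^{-ck|\xi-\xi'|}|f(\xi')|\,d\xi'.
$$

**Proof.** In the variable $X=k\xi$, the system becomes $-r_{XX}+s^2r=f$ and $kw=-r_X$. By the maximum principle, bounded solutions are unique, and the Green function lies between $0$ and $e^{-c|X-X'|}/(2c)$. This gives existence and the bound for $r$. The bound for $kw$ follows from the equation and the inequality $|r_X(X)|\le C\int_X^{X+1}(|r|+|r_{XX}|)$. ∎

**Proposition 11.** *Let $b$ be continuous and $B$ be $C^1$ on an interval, with $\|b\|_{L^1}+\|\dot B\|_{L^1}\le A$. Between any two points, the propagators of $\dot\zeta=(b+\dot B)\bar\zeta$ and $\dot\zeta=b\bar\zeta$ differ in norm by at most $C(A)\sup|B|$.*

**Proof.** Both propagators have norm at most $e^A$. If $\zeta$ solves the first equation, then $\zeta_1=\zeta-B\bar\zeta$ satisfies

$$
\dot\zeta_1=b\,\overline{\zeta_1}+\Big(b\bar B-B\,\overline{(b+\dot B)}\Big)\zeta.
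$$

The coefficient of the last term has $L^1$ norm at most $2A\sup|B|$. Duhamel's formula gives the result. ∎
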